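# Failure of Anderson localization for Gevrey quasi-periodic potentials at every Diophantine frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Diophantine frequency we construct a Gevrey Morse potential with four critical points such that, at a sequence of couplings tending to infinity, the Lyapunov exponent is uniformly positive and the Schrödinger operator has singular continuous spectrum for almost every phase. We also show that, at any fixed large coupling, an arbitrarily small Gevrey perturbation of the almost Mathieu potential $\cos 4\pi x$ makes most of the spectral mass singular continuous.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. On $\ell^2(\mathbb Z)$ consider
$$(H_{\varepsilon,v}(x)\phi)(n)=\varepsilon\big(\phi(n+1)+\phi(n-1)\big)+v(x+n\alpha)\phi(n).$$
Small $\varepsilon$ means large coupling. Write $L(E)$ for the Lyapunov exponent and $\nu$ for the density of states measure. Throughout, $\alpha$ is Diophantine: for some $\gamma>0$ and integer $\tau\ge1$,
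$$\|n\alpha\|_{\mathbb T}\ge\gamma|n|^{-\tau}\qquad(n\ne0).$$

For a smooth nondegenerate $v$, does large coupling, or positivity of $L$, force Anderson localization for almost every $x$? The best known results all point to a positive answer.

- For $C^2$ Morse potentials with **two** critical points, localization holds for small $\varepsilon$ and a.e. $x$. See Sinai [S], Fröhlich–Spencer–Wittwer [FSW] and Forman–VandenBoom [FV].
- The same holds for **every nonconstant analytic** potential, by Cao–Shi–Zhang [CSZ]. For the cosine it holds for all $\varepsilon<1/2$, by Jitomirskaya [J].
- Eliasson [E] proved pure point spectrum for small $\varepsilon$ and a.e. $x$ for Gevrey potentials, under transversality conditions on $v(x+t)-v(x)$.
- For **almost every frequency**, localization holds for analytic potentials with $L>0$ (Bourgain–Goldstein [BG]). Klein [K] proved a large-coupling version for Gevrey potentials without flat points.

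The known examples of singular continuous spectrum with smooth $v$ and $L>0$ use Liouville frequencies [AS] or a null set of phases [JS]. The generic absence of eigenvalues in [BD] concerns merely continuous potentials. To my knowledge, no example was known with smooth $v$, Diophantine $\alpha$, positive $L$ and a positive-measure set of phases.

We show that the answer is negative. Put
$$f(x)=\cos4\pi x,\qquad A=240\tau^2,\qquad s=4A^2,\qquad \|w\|_G=\sum_l|\hat w(l)|e^{|l|^{1/s}}.$$
Functions with $\|w\|_G<\infty$ are Gevrey of order $s$, and in particular $C^\infty$.

**Theorem 1.** For every $\delta>0$ there are a real $v$ with $\|v-f\|_G<\delta$ and a sequence $\varepsilon_i\downarrow0$ with the following property. For each $\varepsilon=\varepsilon_i$ there is a compact set $K\subset\mathbb R$ such that:

- **(a)** $L(E)\ge0.9\log(1/\varepsilon)$ for all $E\in\mathbb R$;
- **(b)** for every $x$, the operator $H_{\varepsilon,v}(x)$ has no eigenvalue in $K$;
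- **(c)** $\nu(K)>0$.

Consequently $H_{\varepsilon_i,v}(x)$ has a nonzero singular continuous part for all $i$ and a.e. $x$.

**Theorem 2.** There are $\varepsilon_*,C>0$, depending only on $\gamma,\tau$, such that the following holds. For every $0<\varepsilon<\varepsilon_*$ and every $\delta>0$ there are a real $v$ with $\|v-f\|_G<\delta$ and a compact set $K$ satisfying (a), (b) and
$$\nu(K)\ge1-C/\log(1/\varepsilon).$$

For small $\delta$, the potential in Theorem 1 is Morse with exactly four critical points. Thus the theorem of [FV] does not extend from two critical points to four, and that of [CSZ] does not extend from analytic to Gevrey Morse potentials. Likewise, the transversality assumptions in [E] and the exceptional set of frequencies in [K] cannot be dropped. In Theorem 2 the unperturbed operator is the almost Mathieu operator with frequency $2\alpha$, which is localized for a.e. phase.

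The exponent $s$ is not optimized, and we do not determine the spectral type outside $K$.

**Method.** We use the key idea of Ge–Wang–You–Zhao [GWYZ], who built on Wang–You [WY]. At each scale, the deviation from a prescribed degenerate model is exponentially small, while a Gevrey cutoff has subexponential cost. The model can therefore be restored at every scale without leaving the Gevrey class. Those papers, and recently Xu–Zhang [XZ], use this to make the Lyapunov exponent discontinuous.

Our degeneracy is a different one: eigenvalue branches are kept exact translates of each other. When the translation is $m\alpha$, two states at distance $m$ resonate for a whole interval of phases. We let them mix in the proportion $4:1$, and we tune the splitting so that the two new branches are translates by $m'\alpha$ with $m'\gg m$. Repeating this forever spreads the states out. The idea of prescribing eigenvalues and solving for the potential goes back to Craig [C] and Pöschel [P].

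**Conventions.** The constants $C,c$, and those in $O(\cdot)$, depend only on $\gamma,\tau$. Unmarked norms are $\ell^2$ norms. $H_I$ is the restriction of $H$ to $I\subset\mathbb Z$, and vectors on $I$ are extended by zero.

## 2. Two a priori estimates

Let $\mathcal V$ be a fixed $\|\cdot\|_G$-ball of real functions around $f$, of radius at most $1$ and so small that $\|v-f\|_{C^2}\le1/10$ on it. Uniformly in $v\in\mathcal V$ and $E$,
$$|\{x:|v(x)-E|<t\}|\le C\sqrt t.\tag{2.1}$$

Put $\Gamma=\log(6/\varepsilon)$ and $P_{i,j}=\det[\varepsilon^{-1}(E-H_{(i,j)})]$, with $P_{i,i}=0$ and $P_{i,i+1}=1$. Then $j\mapsto P_{i,j}$ solves $H\phi=E\phi$, and $|P_{i,j}|\le e^{\Gamma(j-i)}$ for $|E|\le3$. Every solution on $(i,k)$ satisfies Poisson's formula
$$P_{i,k}\,\phi(j)=P_{j,k}\,\phi(i)+P_{i,j}\,\phi(k),\qquad i\le j\le k.\tag{2.2}$$

We use two classical facts.

- By the Erdős–Turán inequality, $\{x+in\alpha\}_{0\le i<m}$ has discrepancy at most $Cn^\tau m^{-1/(\tau+1)}$.
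- Cartan's estimate [L, Lecture 11]: let $F$ be holomorphic with $|F|\le e^M|F(x_0)|$ on $|z-x_0|\le6\varrho$, and let $\Lambda\ge1$. Then $|F|\ge e^{-CM\Lambda}|F(x_0)|$ on $[x_0-\varrho,x_0+\varrho]$, outside a set of measure $e^{-\Lambda}\varrho$.

The first lemma is essentially due to Klein [K] and follows the scheme of [GS, BGS]. We include a proof because we need uniformity in $v$.

**Lemma 3.** Let $b=1/(4\tau+4)$, $B=(3s+3+\tau)/b$, $n_0=\lfloor\Gamma/2\rfloor$ and $n_{j+1}=n_j^B$. If $\varepsilon$ is small, then for all $v\in\mathcal V$, $|E|\le3$ and $n=n_j$,
$$|\{x:|P_{0,2n}(x)|<e^{1.8\Gamma n}\}|\le e^{-n^b}.$$
Moreover, (a) holds for every $v\in\mathcal V$.

*Proof.* Put $\kappa_j=2^{-j}\Gamma/100$. We construct numbers $L_j$, with $L_0=\Gamma$ and $|L_{j+1}-L_j|\le3\kappa_j$, such that outside a set of measure $e^{-n_j^b}$,
$$\big|t^{-1}\log|P_{0,t}|-L_j\big|\le\kappa_j\qquad(t=n_j,\,2n_j).\tag{2.3}$$
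This suffices for the first claim, since $L_j-\kappa_j\ge0.9\Gamma$.

For $j=0$, by (2.1) we have $|v(x+i\alpha)-E|\ge\varepsilon^{1/200}$ for all $0<i<2n_0$, outside a set of measure $Cn_0\varepsilon^{1/400}$. Then $|P_{0,t}|\ge(\varepsilon^{-199/200}-1)^{t-1}$, which gives (2.3).

Assume (2.3) for $n=n_j$. Let $N=n^B$ and $t\in\{N,2N\}$. Put
$$U_i=P_{(i-1)n,(i+1)n},\qquad V_i=P_{(i-1)n,in},\qquad W_i=P_{0,in}.$$
Outside a set $\mathcal B$ of measure $Ne^{-n^b}$, the bounds (2.3) hold for all $U_i,V_i$ with $i\le2N/n$. By (2.2), $V_iW_{i+1}=U_iW_i-V_{i+1}W_{i-1}$. Since $|U_i|\ge e^{1.8\Gamma n}$ and $1\le|V_i|\le e^{\Gamma n}$, induction on $i$ gives
$$W_{i+1}/W_i=(U_i/V_i)(1+O(e^{-n})).\tag{2.4}$$

Truncating the Fourier series of $v$ at degree $n^{3s}$ changes $v$ by at most $e^{-n^3}$. Since $\Gamma\le3n$, it changes $P_{0,n}$ and $P_{0,2n}$ by at most $1$. Let $u_1,u_2$ be the logarithms of the moduli of these two truncated determinants, clipped to the ranges allowed by (2.3). They have $O(n^{3s+1})$ intervals of monotonicity, hence variation $O(n^{3s+3})$. Sum the logarithms in (2.4) and apply Koksma's inequality with the discrepancy bound. Outside $\mathcal B$ we get
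$$\log|P_{0,t}|=tL_{j+1}+O(N^{1-3b}),\qquad L_{j+1}:=\frac1n\int(u_2-u_1).\tag{2.5}$$
The clipping ensures $|L_{j+1}-L_j|\le3\kappa_j$.

In the same way, $P_{0,t}$ is within $1$ of a trigonometric polynomial $\tilde P$ of degree at most $d=2N^{3s+1}$. Every point is within $1/(100d)$ of the complement of $\mathcal B$. Bernstein's inequality therefore extends the upper bound in (2.5) for $\tilde P$ to all of $\mathbb T$, and hence to $|\operatorname{Im}z|\le6/d$.

Cover $\mathbb T$ by $O(d)$ intervals of radius $1/d$ centered outside $\mathcal B$, and apply Cartan's estimate with $\Lambda=N^{2b}$. This gives $\log|P_{0,t}|=tL_{j+1}+O(N^{1-b})$ outside a set of measure $Ce^{-N^{2b}}$. So (2.3) holds for $j+1$.

Since $P_{0,2n}$ is an entry of a transfer matrix of length $2n-1$, we get $L(E)\ge0.9\Gamma$ for $|E|\le3$. For $|E|>3$ we have $|E-v|\ge1.9$, and the recursion gives (a) directly. ∎

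**Lemma 4.** Let $\varepsilon$ be small, $v\in\mathcal V$, $|E|\le2$, $h\ge\Gamma/2$ and $\eta=\exp(-(\log h)^{4A})$. Suppose that $\|(H(x)-E)\varphi\|\ge\eta\|\varphi\|$ for all $\varphi$ supported in an interval $I$. If $u$ is a real potential with $\|u\|_\infty\le\eta^3$, and $(H(x)+u-E)\phi=0$ on $I$, then
$$|\phi(j)|\le e^{2h-\operatorname{dist}(j,\mathbb Z\setminus I)}\|\phi\|_\infty .$$

*Proof.* Choose a scale $\ell$ from Lemma 3 with $\ell\le h<\ell^B$. Suppose $I'=[j-\ell,j+\ell]\subset I$. Let $M(x)$ be $H_{I'}(x)-E$ with $\sqrt{-1}$ added to its first and last diagonal entries.

If $\|\varphi\|=1$ and $\|M\varphi\|=\lambda$, taking the imaginary part of $\langle\varphi,M\varphi\rangle$ shows that both end values of $\varphi$ are at most $\sqrt\lambda$ in modulus. Thus $\eta\le\lambda+2\sqrt\lambda$, so $\|M(x)^{-1}\|\le9\eta^{-2}$.

Since $e^{-\ell^b}<\eta^3$, there is $x'$ within $\eta^3$ of $x$ such that $|P_{j-\ell,j+\ell}(x')|\ge e^{1.8\Gamma\ell}$. Perturbing $M(x)$ by $O(\eta^3)$ changes the modulus of its determinant, and the norm of its inverse, by at most a factor $2$. Jacobi's complementary minor identity for $M(x')$ therefore gives
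$$|\det(M(x)+u)|\ge\tfrac14|\det M(x')|\ge c\,\eta^4\varepsilon^{2\ell-1}e^{1.8\Gamma\ell}.$$

Expand $\det(M(x)+u)$ in the two added entries. For some $i\in\{j-\ell-1,j-\ell\}$ and $k\in\{j+\ell,j+\ell+1\}$, the determinant $P_{i,k}$ of $H(x)+u$ has modulus at least $c\eta^4e^{1.8\Gamma\ell}$. By (2.2),
$$|\phi(j)|\le e^{-\ell-1}\max_{|j'-j|\le\ell+1}|\phi(j')|.$$
Iterating this inequality proves the lemma. ∎

## 3. The inductive structure

Fix a large integer $h_0$ and put
$$h_{k+1}=h_k^A,\qquad \rho_k=h_{k+1}^{-2},\qquad Y_{\max}=[1/h_0,\ 1/4-1/h_0].$$
A *$k$-correction* is a real function $w$ with
$$|\hat w(l)|\le\exp\big(-\tfrac35h_k-\sqrt{|l|/h_{k+2}}\big).$$
Splitting the sum at $|l|=h_{k+2}^2$ shows that $\|w\|_G\le e^{-h_k/2}$.

Let $\mathcal V_k$ be the set of sums $f+w_0+\dots+w_{k-1}$, where $w_j$ is a $j$-correction. Then $\mathcal V_k\subset\mathcal V$, and every $\mathcal E\in\mathcal V_k$ has $\mathcal E'\le-1/h_0$ on $Y_{\max}$.

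### Systems

A *system of level $k$* for $v\in\mathcal V_k$ consists of:

- a number $\varepsilon\in[e^{-h_k-2},e^{-h_0-1}]$ and a model eigenvalue function $\mathcal E\in\mathcal V_k$;
- a union $Y\subset Y_{\max}$ of at most $h_{k+1}$ disjoint closed intervals;
- locally constant offsets $\omega_\pm:Y\to\mathbb T$, which define four *branches* $a=(\pm,1),(\pm,2)$ by
$$\theta_{\pm,1}(y)=\pm y,\qquad\theta_{\pm,2}(y)=\pm y+\omega_\pm(y);$$
- real unit vectors $\psi_{a,y}$, for $y\in Y$, supported in $[-3h_k,3h_k]$.

No regularity of $\psi_{a,y}$ in $y$ is required. Put
$$\mu=\sup_{a,y}\|\psi_{a,y}\|_\infty,\qquad Y^\circ=\{y:[y-\rho_k,y+\rho_k]\subset Y\}.$$

A *state at phase $x$* is a triple $\xi=(a,y,n)$ with $x+n\alpha=\theta_a(y)$. It has parameter $y_\xi=y$, site $n$, energy $\mathcal E(y)$ and vector $\psi_\xi=\psi_{a,y}(\cdot-n)$. Writing $H=H_{\varepsilon,v}$, we require three properties.

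**(S1)** The map $(a,y)\mapsto\theta_a(y)$ is injective. Thus each site carries at most one state.

**(S2)** $\|(H(\theta_a(y))-\mathcal E(y))\psi_{a,y}\|\le e^{-h_k}$.

**(S3)** If $x\in\mathbb T$, $y\in Y^\circ$, $\|\phi\|=1$ and $\|(H(x)-\mathcal E(y))\phi\|\le\rho_k^2$, then
$$\Big(\sum_\xi|\langle\phi,\psi_\xi\rangle|^2\Big)^{1/2}\ge\tfrac12+2^{-k-2},$$
where the sum is over the states at phase $x$.

We will use the following form of Bessel's inequality. If $\|\varphi_\xi\|\le1$ and each site lies in the support of at most $N$ of the $\varphi_\xi$, then $\sum|\langle\phi,\varphi_\xi\rangle|^2\le N\|\phi\|^2$. Apply it to both terms on the right of
$$(\mathcal E(y_\xi)-\mathcal E(y))\langle\phi,\psi_\xi\rangle=\langle(H-\mathcal E(y))\phi,\psi_\xi\rangle-\langle\phi,(H-\mathcal E(y_\xi))\psi_\xi\rangle.\tag{3.1}$$
For unit $\phi$, $y\in Y$ and $\varrho>0$, this gives
$$\Big(\sum_{|y_\xi-y|>\varrho}|\langle\phi,\psi_\xi\rangle|^2\Big)^{1/2}\le\frac{Ch_k^2}{\varrho}\big(\|(H-\mathcal E(y))\phi\|+e^{-h_k}\big).\tag{3.2}$$

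**Starting a system.** Let $Y\subset Y_{\max}$ be a closed interval and put $Z(Y)=\{\pm y,\ \pm y+\frac12:y\in Y\}$. Suppose $e^{-h_k-2}\le\varepsilon\le e^{-h_k-1}$ and
$$v=f\ \text{ on }Z(Y),\qquad |v(x)-f(y)|\ge\rho_k/h_0\ \text{ for }x\notin Z(Y),\ y\in Y^\circ.\tag{3.3}$$
Take $\mathcal E=f$ and $\omega_\pm=\frac12$, and let every $\psi_{a,y}$ be the unit vector at $0$. This is a system of level $k$. Indeed, (S1) and (S2) are clear. In (S3), the part of $\phi$ on sites carrying no state has norm at most $h_0(\rho_k^2+2\varepsilon)/\rho_k<1/4$.

### Configurations

Theorem 1 requires several couplings to share one potential. A *configuration of level $k$* consists of $v\in\mathcal V_k$, at most $k+1$ systems of level $k$ for $v$, and a union $Z\subset\mathbb T$ of at most $4(k+1)$ arcs, subject to one more condition.

**(S4)** For every $x$ and every finitely supported real family $(t_\xi)$, indexed by the states of all the systems at phase $x$,
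$$\sum_{j:\,x+j\alpha\in Z}\Big|\sum_\xi t_\xi\psi_\xi(j)^2\Big|\ge6^{-k}\sum_\xi|t_\xi|.$$

This condition lets us move the eigenvalues independently by changing $v$ on $Z$.

A configuration is *symmetric* if it has one system, $v=f$, $\omega_\pm=\frac12$, and $\psi_{(\pm,i),y}(j)=\psi_{(+,1),y}(\pm j)$.

At level $k$ we abbreviate
$$h=h_k,\quad R=h_{k+1},\quad\eta_0=e^{-(\log h)^{3A}},\quad\eta=e^{-(\log h)^{4A}},\quad g=e^{-\sqrt h}.$$
In the list $R^{-1},\eta_0,\eta,g,e^{-h}$, each number is smaller than any fixed power of the preceding one once $h_0$ is large.

A system is of type (N), respectively (R), if every value $\omega$ of its offsets satisfies the corresponding condition below.

**(N)** $\|\omega-j\alpha\|_{\mathbb T}\ge g$ for $|j|\le h$, and $\|\omega-j\alpha\|_{\mathbb T}\ge\eta_0$ for $h<|j|\le20R$.

**(R)** $\omega=m\alpha$ for some integer $m\in[h^2,2h^2]$.

The value $\frac12$ satisfies (N), since $\|\frac12-j\alpha\|_{\mathbb T}\ge\frac12\|2j\alpha\|_{\mathbb T}$ for $j\neq0$.

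**Proposition 5.** Take a configuration of level $k$ in which each system is of type (N) or (R). For each system of type (N), prescribe constants $\sigma_\pm$ with $|\sigma_\pm|\le e^{-2R}$. For each system of type (R), prescribe an $e^{-2R}$-dense set $\mathcal M\subset\mathbb T$.

Then there are a $k$-correction $w$ supported in $Z$ and a configuration of level $k+1$ for $v+w$, with the same $Z$, in which (S4) holds with constant $6^{-k}/2$. Each system is replaced by one with the same $\varepsilon$ and $\mathcal E$, whose other data (marked $\sharp$) satisfy:

1. $Y^\sharp\subset Y^\circ$ and $|Y\setminus Y^\sharp|\le C/R$.
2. $\omega_\pm^\sharp=\omega_\pm\mp\sigma_\pm$. In type (R), the $\sigma_\pm$ are locally constant, $e^{-6h^3}\le|\sigma_\pm|\le e^{-h}$, and $\omega^\sharp_\pm\in\mathcal M$.
3. $\mu^\sharp\le\mu+1/R$ in type (N), and $\mu^\sharp\le0.9\mu+1/R$ in type (R).

If the configuration is symmetric and $\sigma_\pm=0$, one may instead keep $v=f$, add a $k$-correction to $\mathcal E$, and obtain a symmetric configuration satisfying 1–3.

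## 4. Proof of Proposition 5

Truncating $v$ and each $\mathcal E$ at degree $R^4$ keeps them in $\mathcal V_k$ and changes them by at most $e^{-2R}$. In Steps 1–5, $v$ and $\mathcal E$ denote these truncations. Then (S2) holds with $2e^{-h}$, and (S3) holds with $\rho_k^2/2$ in its hypothesis.

### Step 1. Isolating the states

For each system, let $Y'$ be the set of $y\in Y^\circ$ such that
$$\|\theta_{a'}(y)-\theta_a(y)-j\alpha\|_{\mathbb T}\ge R^{-4}$$
for all $|j|\le20R$ and all branches $a,a'$ of opposite signs. These differences have slope $\pm2$ in $y$. So $Y'$ has $O(R^2)$ components and $|Y\setminus Y'|\le C/R$.

A *cluster* is a single state $(a,y,n)$ in type (N). In type (R) it is a pair of states $((\pm,1),y,n)$ and $((\pm,2),y,n+m)$, where $\omega_\pm(y)=m\alpha$. In both cases we require $y\in Y'$. We call $n$ the site of the cluster, and put $E=\mathcal E(y)$ and $\Omega=[n-10R,n+10R]$.

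Let $(a,y,n)$ be the first state of a cluster. Let $(a',y',n+j)$, with $|j|\le20R$, be a state of the same system outside the cluster. We claim that
$$|y-y'|\ge g,\qquad\text{and}\qquad|y-y'|\ge\eta_0\ \text{ if }|j|>h.\tag{4.1}$$
We may assume $|y-y'|<\rho_k$. Then $y,y'$ lie in one component of $Y$, so
$$|y-y'|=\|\theta_{a'}(y)-\theta_a(y)-j\alpha\|_{\mathbb T}.$$
For opposite signs, use the definition of $Y'$. For $a=a'$, use the Diophantine condition. For distinct branches of the same sign, use (N), or the Diophantine condition in type (R). This proves (4.1).

The corresponding energies thus differ by at least $g^2$, and by at least $\eta_0^2$ if $|j|>h$. For unit vectors $\phi$ supported in $\Omega$ we deduce
$$\|(H-E)\phi\|\ge g^3\quad\text{if $\phi$ is orthogonal to the vectors of the cluster},\tag{4.2}$$
$$\|(H-E)\phi\|\ge\eta\quad\text{if $\phi$ vanishes within $4h$ of the sites of its states}.\tag{4.3}$$
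Indeed, $\phi$ overlaps only $O(R)$ states. If (4.2) failed, (3.1) would bound every overlap by $2g$. If (4.3) failed, it would bound every overlap by $2\eta/\eta_0^2$, because the states with $|j|\le h$ have overlap zero. Either bound contradicts (S3).

### Step 2. Choosing a box

For each state $\xi$ of the cluster, choose $p_\xi$ with $|\psi_\xi(p_\xi)|\ge(7h)^{-1/2}$. Let $S$ be the set of these one or two sites. The two vectors of a pair have disjoint supports.

Let $\phi$ be a unit vector supported in $\Omega\setminus S$, and put $\lambda=\|(H_{\mathbb Z\setminus S}-E)\phi\|$. Pairing $(H-E)\phi$ with $\psi_\xi$ bounds its value at $p_\xi$, and gives
$$\|(H-E)\phi\|\le C\sqrt h\,(\lambda+e^{-h}).$$
Since $\phi$ vanishes on $S$, its component orthogonal to the cluster has norm at least $c/\sqrt h$. Applying (4.2) to this component yields
$$\lambda\ge g^4.\tag{4.4}$$

It follows that there is an interval $I$, with left endpoint $n-4R$ or $n-4R-1$ and right endpoint $n+4R$ or $n+4R+1$, such that
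$$\|(H_{I\setminus S}-E)^{-1}\|\le g^{-9}.\tag{4.5}$$
For the component between two points of $S$, this is immediate from (4.4). For the right component, put $j=n+4R$. Suppose that both endpoints $j$ and $j+1$ give eigenvalues within $g^9$ of $E$, with unit eigenvectors $\phi$ and $\phi'$. Green's identity gives $\varepsilon|\phi(j)\phi'(j+1)|\le2g^9$. One of the two vectors then has $\lambda\le g^9+\sqrt{2g^9}$, contrary to (4.4). The left component is treated in the same way.

### Step 3. Towers on which determinants are almost constant

Put
$$Q=R^{4\tau^2},\qquad r=Q^{-20},\qquad\beta=Q^{-9},$$
so that $h_{k+2}=r^{-3}$.

Two consecutive continued fraction denominators of $\alpha$ give the standard partition of $\mathbb T$ into two towers $\bigsqcup_{0\le j<q}(\Delta+j\alpha)$. Each base $\Delta$ is an arc, and the heights $q$ are the two denominators. By the Diophantine condition we can take both heights in $[R^2,Q]$.

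The energy of a state at a site $n\in[0,Q)$, as a function of the phase $z$, has the form
$$E(z)=\mathcal E(\pm(z+n\alpha-\omega)),$$
where $\omega$ is $0$ or a value of $\omega_\pm$. Over all systems there are at most $Q^2$ such functions. For each of them and each interval $I'\subset[0,Q)$, the function
$$D(z)=\det(H_{I'}(z)-E(z)),$$
formed with the $\varepsilon$ of that system, is a trigonometric polynomial of degree at most $Q^2$.

Mark the zeros in $\mathbb C/\mathbb Z$ of those $D$ that do not vanish identically. Also mark the points $x$ for which some $x+j\alpha$, $0\le j<Q$, is an endpoint of $Z$, or the image under some $\theta_a$ of an endpoint of $Y'$. At most $Q^7$ points are marked.

Cut each base into intervals $J$ of length $r$, discarding a shorter remainder. Call $J$ *good* if its center $x_J$ is at distance at least $Q^{-9}$ from every marked point. Factoring $D$ shows that $|D'/D|\le CQ^{11}$ on $|z-x_J|\le r$. Hence, for good $J$ and every $D$,
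$$D(z)=D(x_J)(1+O(\beta))\qquad(|z-x_J|\le r).\tag{4.6}$$

Let $J^-$ be the closed interval obtained by removing length $r^2$ from each end of $J$. Let $X$ be the union, over both towers, of the arcs $J^-+n\alpha$ with $J$ good and $11R\le n\le q-11R$. It consists of at most $1/r$ disjoint closed arcs, and
$$|\mathbb T\setminus X|\le C\big(R^{-1}+Q\cdot Q^7Q^{-9}+Qr\big)\le C/R.$$

Fix a good $J$. A cluster at phase $x_J$ is *active* if its site lies in $[10R,q-10R]$. Because endpoints were marked, the same clusters persist for all $x\in J$, with the same branches, sites and offsets. Let $\Xi$ be the set of their states, over all systems. For each active cluster choose $S$ and $I$ as in Step 2, at the phase $x_J$. In Steps 4 and 5, $\psi_\xi$ denotes the vector at phase $x_J$.

### Step 4. The eigenvalue equations

For a single state put $I_\xi=I$. For a pair $\xi,\xi'$, with $p=p_\xi<p'=p_{\xi'}$, put
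$$I_\xi=I\cap(-\infty,p'),\qquad I_{\xi'}=I\cap(p,\infty).$$
For complex $z,t$ and a complex potential $u$ on $[0,q)$, let
$$M=H(z)+u-E(z)-t,\qquad |z-x_J|\le r,\quad\|u\|_\infty\le g^{12},\quad|t|\le g^{12}.\tag{4.7}$$

Each entry of the inverse of $M_{I\setminus S}$ is either zero or, up to a constant, a product of two interval determinants divided by a third. By (4.5) and (4.6), this inverse has norm at most $2Qg^{-9}\le g^{-10}$ when $u=t=0$. It therefore has norm at most $2g^{-10}$ throughout (4.7).

Define $\phi_\xi(z,u,t)$ on $I_\xi$ by
$$\phi_\xi(p_\xi)=\psi_\xi(p_\xi),\qquad M\phi_\xi=0\ \text{ on }I_\xi\setminus\{p_\xi\}.$$
By (S2), $\phi_\xi(x_J,0,0)=\psi_\xi+O(g^{-9}e^{-h})$. Changing $z$ multiplies each entry by $1+O(\beta)$. Changing $u$ and $t$ adds $O(g^2)$. Thus, throughout (4.7),
$$\|\phi_\xi-\psi_\xi\|\le C\beta.\tag{4.8}$$

For real $x\in J$, let $\psi^x_\xi$ be the vector of the state at phase $x$. By (S2) and the same inverse bound, it is within $2g^{-10}e^{-h}$ of a multiple of $\phi_\xi(x,0,0)$. Hence
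$$\psi_\xi^x=\pm\psi_\xi+O(\beta).\tag{4.9}$$

Consider the Schur complement
$$F_\xi(z,u,t)=\phi_\xi^{\mathsf T}M\phi_\xi=\psi_\xi(p_\xi)^2\,\frac{\det M_{I_\xi}}{\det M_{I_\xi\setminus\{p_\xi\}}}.$$
At $(x_J,0,0)$ it equals $\psi_\xi^{\mathsf T}M\phi_\xi=O(e^{-h})$. Variations of $\phi_\xi$ vanish at $p_\xi$, so they do not contribute to the derivatives of $F_\xi$. Using (4.6) and (4.8), we obtain
$$F_\xi(z,0,0)=O(e^{-h}),\qquad\frac{\partial F_\xi}{\partial u(j)}=\phi_\xi(j)^2,\qquad\frac{\partial F_\xi}{\partial t}=-1+O(\beta).\tag{4.10}$$

We will choose $u$ so that
$$F_\xi(z,u,0)=\Theta_\xi(z,u)\qquad(\xi\in\Xi),\tag{4.11}$$
for right-hand sides that we now define.

**Single states.** Put $\Theta_\xi=0$. Then (4.11) says that $\phi_\xi$ is an eigenvector of $H_I(z)+u$ with eigenvalue $E(z)$.

**Pairs.** Put $T=\phi_{\xi'}^{\mathsf T}M\phi_\xi$. A combination of $\phi_\xi$ and $\phi_{\xi'}$ lies in $\ker M_I$ exactly when its coefficient vector lies in the kernel of
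$$\begin{pmatrix}F_\xi&T\\T&F_{\xi'}\end{pmatrix}.\tag{4.12}$$
By (2.2) and the constancy of the Wronskian, for $p\le j<p'$,
$$T=\frac{\varepsilon\,\psi_\xi(p)\psi_{\xi'}(p')}{\det(-\varepsilon^{-1}M_{(p,p')})}=\varepsilon\big(\phi_\xi(j)\phi_{\xi'}(j+1)-\phi_\xi(j+1)\phi_{\xi'}(j)\big).$$

Let $T_0=T(x_J,0,0)$. The first expression shows that $T=T_0(1+O(\beta))$ throughout (4.7). Here we use (4.6) for $z$, while $u$ and $t$ change the determinant by a factor $1+O(Qg^2)$. The first expression also bounds $|T_0|$ from below, since $\Gamma\le2h$ and $p'-p\le2h^2+6h$. For an upper bound, take $j$ midway between the two sites in the second expression, and apply (4.3) and Lemma 4 on $(n+4h,\,n+m-4h)$. The result is
$$e^{-5h^3}\le|T_0|\le e^{-h^2/2}.$$

Let $y(z)=\pm(z+n\alpha)$ be the parameter of the pair. Choose a real constant $\sigma$ such that
$$\Big|\sigma-\frac{5T_0}{2\mathcal E'(y(x_J))}\Big|\le e^{-2R},\qquad m\alpha\mp\sigma\in\mathcal M.$$
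Then $e^{-6h^3}\le|\sigma|\le e^{-h}$. Since $|\mathcal E''|\le C$ on $|\operatorname{Im}z|\le R^{-4}$ and $|\mathcal E'(y(x_J))|\ge1/h_0$,
$$d(z):=\mathcal E(y(z)+\sigma)-\mathcal E(y(z))=T_0\big(\tfrac52+O(\beta)\big).$$

We want (4.12) to be singular at both $t=0$ and $t=d(z)$. Write $F_\xi(z,u,0)=T_0X_1$ and $F_{\xi'}(z,u,0)=T_0X_2$. The two conditions read
$$X_1X_2=b_0,\qquad(X_1-a_1)(X_2-a_2)=b_1,\tag{4.13}$$
where
$$b_0=\frac{T(z,u,0)^2}{T_0^2},\qquad b_1=\frac{T(z,u,d)^2}{T_0^2},\qquad a_1=\frac{F_\xi(z,u,0)-F_\xi(z,u,d)}{T_0},$$
and $a_2$ is defined like $a_1$ with $\xi'$. These coefficients are holomorphic in $(z,u)$. They satisfy $b_i=1+O(\beta)$ and, by (4.10), $a_i=\frac52+O(\beta)$.

For $b_i=1$ and $a_i=\frac52$, the system (4.13) has the solution $(\frac12,2)$, with Jacobian $-15/4$. The implicit function theorem gives a holomorphic solution
$$(X_1,X_2)(z,u)=(\tfrac12,2)+O(\beta),$$
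which is real for real arguments. Define $(\Theta_\xi,\Theta_{\xi'})$ to be $T_0$ times this solution.

If (4.11) holds, then at $t=0$ and $t=d$ the matrix (4.12), divided by $T_0$, is singular and within $O(\beta)$ of
$$\begin{pmatrix}1/2&1\\1&2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}-2&1\\1&-1/2\end{pmatrix}$$
respectively. So $H_I(z)+u$ has the eigenvalues $\mathcal E(y(z))$ and $\mathcal E(y(z)+\sigma)$, with eigenvectors
$$\frac{2\psi_\xi-\psi_{\xi'}}{\sqrt5}+O(\beta),\qquad\frac{\psi_\xi+2\psi_{\xi'}}{\sqrt5}+O(\beta).\tag{4.14}$$
We assign the first to $\xi$ and the second to $\xi'$.

### Step 5. Solving the equations and gluing

By (S4) and the Hahn–Banach theorem, there are real potentials $W_\xi$, supported in $\{j\in[0,q):x_J+j\alpha\in Z\}$, such that
$$\|W_\xi\|_\infty\le6^k,\qquad\sum_jW_\xi(j)\psi_{\xi'}(j)^2=\delta_{\xi\xi'}\quad(\xi,\xi'\in\Xi).$$
The map $W\zeta=\sum\zeta_\xi W_\xi$ has norm at most $Q^2$ for the sup norms. Also $|\Theta_\xi|\le e^{-h}$. By Cauchy's estimate, the $u$-derivative of $\Theta_\xi$ has norm at most $\beta$ on $\|u\|_\infty\le g^{12}/2$.

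By (4.8) and (4.10), the map
$$\zeta\mapsto\zeta-F(z,W\zeta,0)+\Theta(z,W\zeta)$$
has derivative $O(\beta Q^2)$ on the ball $\|\zeta\|_\infty\le e^{-3h/4}$ in $\mathbb C^\Xi$, and its value at $0$ is $O(e^{-h})$. It is therefore a contraction of that ball. Its fixed point gives a solution $u_J(z)=W\zeta(z)$ of (4.11). This solution is holomorphic on $|z-x_J|<r$, real for real $z$, and bounded by $e^{-2h/3}$.

Take a cutoff $\chi_J$, compactly supported in the interior of $J$ and equal to $1$ on $J^-$, with $|\chi_J^{(i)}|\le(Cr^{-2})^i(i!)^2$ for all $i\ge0$. Such cutoffs are built from $e^{-1/x}$; see [GWYZ, §2.2]. Define
$$w(x+j\alpha)=\chi_J(x)\,u_J(x)(j)\qquad(J\text{ good},\ x\in J,\ 0\le j<q),\tag{4.15}$$
and $w=0$ elsewhere. The support of $w$ lies in $Z$, because the endpoints of $Z$ were marked.

Cauchy's estimates give $|w^{(i)}|\le e^{-2h/3}(Cr^{-2})^i(i!)^2$. Optimizing in $i$ gives
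$$|\hat w(l)|\le Ce^{-2h/3}e^{-cr\sqrt{|l|}}.$$
Since $h_{k+2}=r^{-3}$, the function $w$ is a $k$-correction.

Now let $x\in J^-$ and $\xi\in\Xi$, and let $n$ be the site of the cluster of $\xi$. Consider the eigenvector assigned to $\xi$. Apply (4.3) at phase $x$, and Lemma 4, on $[n+R/2,n+4R]$ and on its reflection about $n$. For the second state of a pair, absorb $d$ into the perturbation. The eigenvector is then $O(e^{-1.4R})$ at distances $2R$ and $2R+1$ from $n$.

Restrict it to $[n-2R,n+2R]$ and normalize it. Call the result the *successor* of $\xi$ at phase $x$. For the original, untruncated $v$ and $\mathcal E$, the successor solves its eigenvalue equation for $H_{\varepsilon,v+w}(x)$ with error $O(e^{-1.4R})$.

### Step 6. The new configuration

For each system let
$$Y''=\{y\in Y':\theta_a(y)\in X\text{ for all four branches }a\}.$$
By (S1), $Y''$ has $O(1/r)$ components and $|Y'\setminus Y''|\le C/R$. Obtain $Y^\sharp$ by removing length $\rho_{k+1}=r^6$ from both ends of each component. Then $Y^\sharp$ has at most $h_{k+2}$ components, and conclusion 1 holds.

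For $y\in Y''$, each $\theta_a(y)$ is uniquely of the form $x+n\alpha$ with $x\in J^-$ and $0\le n<q$. The state $(a,y,n)$ belongs to an active cluster. The data $(J,n)$ are constant on components of $Y''$. In type (R), let $\sigma_\pm(y)$ be the constant $\sigma$ chosen for the pair of sign $\pm$. In both types, for $y\in Y^\sharp$, set
$$\theta^\sharp_{\pm,1}(y)=\pm y,\qquad\theta^\sharp_{\pm,2}(y)=\theta_{\pm,2}(y-\sigma_\pm).$$
This gives conclusion 2. Since $y-\sigma_\pm$ stays in the same component of $Y''$, (S1) is preserved.

Let $\psi^\sharp_{a,y}$ be the successor of the old state located at $\theta_a^\sharp(y)$, translated to site $0$. It is supported in $[-3R,3R]$. Its energy is $\mathcal E(y)$ exactly in type (R), and up to $O(e^{-2R})$ in type (N). So (S2) holds at level $k+1$.

Fix any phase. By (4.8), (4.9) and (4.14), and after changing the signs of old vectors, every new vector is within $O(\beta)$ of the corresponding one of
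$$\psi_\xi,\qquad\frac{2\psi_\xi-\psi_{\xi'}}{\sqrt5},\qquad\frac{\psi_\xi+2\psi_{\xi'}}{\sqrt5}.\tag{4.16}$$
Here the old vectors are taken at that same phase. The vectors of a pair have disjoint supports and $2/\sqrt5<0.9$, so conclusion 3 follows.

*Proof of (S4).* The squares of the last two vectors in (4.16) are $\frac45\psi_\xi^2+\frac15\psi_{\xi'}^2$ and $\frac15\psi_\xi^2+\frac45\psi_{\xi'}^2$. For real $t,t'$,
$$|\tfrac45t+\tfrac15t'|+|\tfrac15t+\tfrac45t'|\ge\tfrac35(|t|+|t'|).$$
If only one successor of a pair is retained, give the other the coefficient zero. Thus (S4) holds with constant $\frac35\,6^{-k}-C\beta\ge6^{-k}/2$.

*Proof of (S3).* Let $y$ and $\phi$ satisfy the hypothesis of (S3) at level $k+1$. For the old operator and model, $\|(H-\mathcal E(y))\phi\|\le2\rho_{k+1}^2$, so the old (S3) applies. By (3.2), the old states with $|y_\xi-y|>\rho_{k+1}/2$ contribute at most $1/R$.

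The remaining old states form whole clusters, and all their successors are retained. The change of vectors in (4.16) is orthogonal on each cluster. By the Bessel inequality, the errors $O(\beta)$ contribute at most $C\beta\sqrt R\le1/R$. The new lower bound is therefore
$$\tfrac12+2^{-k-2}-2/R\ge\tfrac12+2^{-k-3}.$$

*The symmetric variant.* Keep $u=0$. For each active state $\xi$ of branch $(+,1)$, the map $t\mapsto t+F_\xi(z,0,t)$ is a contraction of $|t|\le e^{-3h/4}$, by (4.10). At its fixed point $t_\xi(z)$, the vector $\phi_\xi$ is an eigenvector of $H_I(z)$ with eigenvalue $\mathcal E(z+n\alpha)+t_\xi(z)$.

Define $w$ by (4.15), taking $u_J(x)(n)=t_\xi(x)$ at the sites of these states and zero elsewhere. Replace $\mathcal E$ by $\mathcal E+w$. Construct the successors for branch $(+,1)$ as before. Define the other three branches by symmetry, using that $f$ is even and $\frac12$-periodic. The new vectors are again within $O(\beta)$ of the old ones up to sign, so the verification above applies unchanged. ∎

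## 5. Proofs of the theorems

### The resonance schedule

Suppose a system has $\omega_\pm=\frac12$ at level $k_0$. Let $k_{l+1}$ be the least $k$ with $h_k\ge\exp(h_{k_l+1}^2)$, and put
$$\mathcal M_l=\{m\alpha:\ h_{k_{l+1}}^2\le m\le2h_{k_{l+1}}^2\}.$$
By the discrepancy bound, $\mathcal M_l$ is $\exp(-2h_{k_l+1})$-dense. We apply Proposition 5 to this system as follows.

- At level $k_0$ it has type (N). Choose $\sigma_\pm$ with $\frac12\mp\sigma_\pm\in\mathcal M_0$.
- At level $k_l$ with $l\ge1$ it has type (R). Use $\mathcal M=\mathcal M_l$.
- At every other level $k>k_0$, use type (N) with $\sigma_\pm=0$.

We must check (N) for $k_l<k<k_{l+1}$. Put $h_*=h_{k_l}$. Each offset has two descriptions,
$$\omega=\omega_*\mp\sigma=m'\alpha,\qquad|\sigma|\le e^{-h_*},\qquad R^2\le m'\le\exp(Ch_*^{2A}).$$
Here $\omega_*=\frac12$ if $l=0$. Otherwise $\omega_*=m\alpha$ with $m\le2h_*^2\le h$.

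Let $|j|\le20R$. If $l\ge1$ and $j=m$, then $\|\omega-j\alpha\|_{\mathbb T}=|\sigma|\ge e^{-6h_*^3}\ge g$, as required. For all other $j$ we have $\|\omega_*-j\alpha\|_{\mathbb T}\ge cR^{-\tau}$. If $e^{-h_*}\le R^{-2\tau}$, this gives $\|\omega-j\alpha\|_{\mathbb T}\ge\eta_0$. If not, then $h_*\le2\tau A\log h$, and
$$\|\omega-j\alpha\|_{\mathbb T}\ge\gamma(2m')^{-\tau}\ge\exp(-C(\log h)^{2A})\ge\eta_0.$$
So (N) holds, and the induction continues forever.

Write $v_k,Y_k,\mu_k$ for the data at level $k$. The potentials converge to some $v\in\mathcal V$, with $\|v-v_k\|_G\le2e^{-h_k/2}$. Type (R) occurs infinitely often, so conclusion 3 of Proposition 5 gives $\mu_k\to0$. Put
$$Y_\infty=\bigcap_kY_k,\qquad K=\mathcal E(Y_\infty).$$

**Lemma 6.** For every $x$, the operator $H_{\varepsilon,v}(x)$ has no eigenvalue in $K$. Moreover $\nu(K)\ge4|Y_\infty|$.

*Proof.* Suppose $H_{\varepsilon,v}(x)\phi=\mathcal E(y)\phi$, with $y\in Y_\infty$ and $\|\phi\|=1$. For every $k\ge k_0$ we have $y\in Y_k^\circ$ and
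$$\|(H_{\varepsilon,v_k}(x)-\mathcal E(y))\phi\|\le2e^{-h_k/2}.$$
Put $\varrho=e^{-h_k/4}$. By (S3) and (3.2), as $k\to\infty$,
$$\Big(\sum_{|y_\xi-y|\le\varrho}|\langle\phi,\psi_\xi\rangle|^2\Big)^{1/2}\ge\tfrac12-o(1).\tag{5.1}$$

The parameters in this sum lie in one component of $Y_k$. Two of these states on the same branch therefore have sites $n\ne n'$ with $\|(n-n')\alpha\|_{\mathbb T}\le2\varrho$. By the Diophantine condition, their supports are disjoint.

Write $\phi=\phi_1+\phi_2$, with $\phi_1$ finitely supported and $\|\phi_2\|\le1/10$. Since there are four branches, the left side of (5.1) is at most
$$2\big(\mu_k\|\phi_1\|_1+\tfrac1{10}\big).$$
This tends to $1/5$, a contradiction.

For the second claim, let $U$ be a closed neighborhood of $K$. Take a large level $k$ of type (N), and fix $x$. Consider the level-$k$ states with parameter in $Y_{k+1}$ and site in $[1,N]$. By (S1) and equidistribution, their number divided by $N$ tends to $4|Y_{k+1}|$.

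Their parameters lie in the set $Y'$ of Step 1. By (4.1) and (S2), their pairwise inner products are $O(e^{-h_k/2})$, and each overlaps only $O(h_k)$ others. Hence $\sum\psi_\xi\psi_\xi^{\mathsf T}\le1+o(1)$ as operators. Here and below, $o(1)\to0$ as $k\to\infty$, uniformly in $N$.

Let $\Pi$ be the spectral projection for $U$ of the restriction of $H_{\varepsilon,v}(x)$ to $[-4h_k,N+4h_k]$. The energies of our states approach $K$ uniformly, and their errors for this operator are $O(e^{-h_k/2})$. So $\|\Pi\psi_\xi\|=1-o(1)$, and
$$\operatorname{tr}\Pi\ge(1-o(1))\sum_\xi\|\Pi\psi_\xi\|^2\ge(1-o(1))\,\#\{\xi\}.$$
Divide by $N$, then let $N\to\infty$ and $k\to\infty$ in this order. The normalized eigenvalue counting measures converge weakly to $\nu$, and $U$ is closed, so $\nu(U)\ge4|Y_\infty|$. Finally let $U$ decrease to $K$. ∎

### Proof of Theorem 2

Take $h_0=\lfloor\log(1/\varepsilon)\rfloor-1$. Start one system at level $0$ with $v=f$, $Y=Y_{\max}$ and $Z=Z(Y_{\max})$. This is a symmetric configuration.

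Use the symmetric variant of Proposition 5 up to a level $k_0$ with $2e^{-h_{k_0}/2}<\delta$. The potential is still $f$ at that level. Then follow the resonance schedule. The limit satisfies $\|v-f\|_G<\delta$, and $|Y_\infty|\ge\frac14-C/h_0$. Lemmas 3 and 6 give the theorem. ∎

### Proof of Theorem 1

Take $h_0$ large, with $2e^{-h_0/2}<\delta$. Put
$$\varepsilon_i=e^{-h_i-1},\qquad Y^{(i)}=\Big[\frac18+\frac{4^{-i}}{32},\ \frac18+\frac{4^{-i}}{16}\Big],\qquad Z_i=Z(Y^{(i)}).$$
The sets $Z_i$ are disjoint. At level $i$, start a new system with coupling $\varepsilon_i$ and interval $Y^{(i)}$, and enlarge $Z$ to $Z_0\cup\dots\cup Z_i$. Then apply Proposition 5, with system $j$ following its own schedule from $k_0=j$. Two conditions must be checked when a system is added.

*Condition (3.3).* The earlier corrections are supported in $Z_0\cup\dots\cup Z_{i-1}$, so $v_i=f$ outside that set. On $Z_j$ with $j<i$, only corrections of level at least $j$ are present, so $|v_i-f|\le2e^{-h_j/2}$ there. The values of $f$ on $Z_j$ and on $Y^{(i)}$ differ by at least $4^{-j}/64$. Together with the monotonicity of $f$ on $[0,\frac14]$, this gives (3.3).

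*Condition (S4).* This is clear for $i=0$. For $i\ge1$, the old systems satisfy it with constant $\kappa=6^{-(i-1)}/2$. Let $t$ and $t'$ be the coefficients of the old and new states. The new vectors are the coordinate vectors at the sites with $x+j\alpha\in Z_i$. So the left side of (S4) is at least
$$\kappa\|t\|_1+(\|t'\|_1-\|t\|_1)_+\ge\frac\kappa3\big(\|t\|_1+\|t'\|_1\big),$$
and $\kappa/3=6^{-i}$.

The construction thus produces a single $v$ with $\|v-f\|_G<\delta$. For system $i$,
$$|Y_\infty|\ge4^{-i}/32-C/h_{i+1}>0.$$
Lemmas 3 and 6 give (a), (b) and (c).

Finally, $\nu(K)$ is the average over $x$ of the $(0,0)$ matrix element of the spectral projection $\mathbf 1_K(H(x))$. By (c), the set of $x$ where this projection is nonzero has positive measure. That set is invariant under the rotation, so it has full measure.

By (b), $H(x)$ has no eigenvector in the range of this projection. By the Ishii–Pastur theorem [CFKS, Chapter 9], positivity of $L$ on $\mathbb R$ excludes absolutely continuous spectrum for a.e. $x$. Hence, for a.e. $x$, the range of $\mathbf 1_K(H(x))$ is a nonzero singular continuous subspace. ∎
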